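\documentclass[12pt]{amsart}
\usepackage{fullpage,url,amssymb}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\mm}{{\mathfrak m}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Function fields over non-archimedean real closed fields]
{Undecidability of function fields over non-archimedean real closed fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}\label{S:introduction}

\begin{definition}
A real closed field is \defi{non-archimedean} if one of its elements
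exceeds every integer.
\end{definition}

The field of real Puiseux series is an example.
The only real closed fields that are not examples are those that embed in $\R$.

\begin{definition}
By a \defi{function field} over $k$ we mean a finitely generated extension
$K \ne k$ in which $k$ is relatively algebraically closed.
\end{definition}

\begin{definition}
Let $K$ be a field and $B \subseteq K$.
A subset of $K^n$ is \defi{Diophantine} in $(K,B)$ if it is a projection of the
solution set of finitely many conditions $G=0$ and $G \in B$,
where the $G$ are polynomials over $K$.
\defi{Hilbert's tenth problem for $(K,B)$ is undecidable} if there is a
finitely generated subring of $K$ such that no algorithm decides the solvability
of such systems with coefficients in that subring.
When only equations are allowed, we omit $B$.
\end{definition}

\begin{theorem}
\label{T:H10}
Hilbert's tenth problem is undecidable for every function field
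over a non-archimedean real closed field.
\end{theorem}

\begin{theorem}
\label{T:Z}
There is a formula $\phi(x)$ in the language of rings, without parameters,
that defines $\Z$ in every function field over a non-archimedean real closed field.
In particular, each of these fields has an undecidable first-order theory.
\end{theorem}

The case of interest is that of a function field of one variable that is not
formally real, such as the function field of the conic $x^2+y^2+1=0$.
In the other cases Theorem~\ref{T:H10} is known:
see \cite{Denef} and \cite{MoretBailly} for formally real function fields,
and apply \cite{KimRoush} and \cite{Eisentraeger} to $K(\sqrt{-1})$
in transcendence degree at least $2$.
The closest earlier result is \cite[Theorem~II]{BDD}.
It treats function fields of one variable over any large field $k$ such that
$k(\sqrt{-1})$ has a separable extension of even degree,
a hypothesis that excludes real closed fields.

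All those proofs depend on anisotropic quadratic forms.
But in the case of interest, as over $\C(t)$, every quadratic form in three
variables is isotropic, by a theorem of Witt.
Our fields seem to be the first function fields of characteristic~$0$ and
cohomological dimension~$1$ shown to be undecidable, even in the sense of
the full first-order theory.
The proof defines no place of the curve.
Instead it finds the integers among the constants, by comparing the
$j$-invariants in three isogeny classes of degenerating elliptic curves.

Theorem~\ref{T:Z} also refines one of the six classes separated in
\cite[Theorem~1.5]{PoonenPop}.

\begin{corollary}
\label{C:classes}
Each of the following classes is separated from the other two by a sentence:
\begin{enumerate}
\item function fields over algebraically closed fields of characteristic~$0$
\item function fields over archimedean real closed fields
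\item function fields over non-archimedean real closed fields
\end{enumerate}
\end{corollary}

These three results are proved in Section~\ref{S:integers}.
In Section~\ref{S:C(t)} the same method gives two theorems about $\C(t)$.
The first was known for valuation rings containing the constants
\cite{Zahidi,MoretBailly}.

\begin{theorem}
\label{T:valuation}
Let $C$ be an algebraically closed field of characteristic~$0$,
and let $B \ne C(t)$ be any valuation ring of $C(t)$.
Then Hilbert's tenth problem for $(C(t),B)$ is undecidable.
\end{theorem}

\begin{definition}
A system $F_1,\ldots,F_m \in \Z[t][Y_1,\ldots,Y_n]$ is
\defi{approximately solvable} over $\C(t)$ if there is a sequence of tuples
$y^{(1)},y^{(2)},\ldots \in \C(t)^n$ of bounded degree such that all
$F_i(y^{(k)})$ are complex numbers, and $F_i(y^{(k)}) \to 0$ as $k \to \infty$.
\end{definition}

\begin{theorem}
\label{T:approximate}
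No algorithm decides approximate solvability over $\C(t)$.
\end{theorem}

\begin{remark}
This paper does not settle the decidability of the pure field $\C(t)$,
or of the function field of $x^2+y^2+1=0$ over $\R$.
The proofs need a non-archimedean topology on the constants.
In the usual topology every isogeny class of $j$-invariants is dense in $\C$,
and there is no analogue of Lemma~\ref{L:powers}.
\end{remark}

\section{Defining isogeny classes}
\label{S:isogeny}

From now on, $C$ is an algebraically closed field of characteristic~$0$.
For $a,b \in C$, write $a \sim b$ if the elliptic curves with $j$-invariants
$a$ and $b$ are isogenous; the equivalence classes are \defi{isogeny classes}.
For $j \in C^\circ := C - \{0,1728\}$, put
\[
        f_j(x) := x^3 - 3j(j-1728)x - 2j(j-1728)^2 .
\]
Then $E_j \colon y^2=f_j(x)$ is an elliptic curve with invariant $j$.

\begin{lemma}
\label{L:Albanese}
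Let $M$ be a function field over $C$.
Then $\{j \in C^\circ : E_j(M) \ne E_j(C)\}$ meets only finitely many
isogeny classes.
\end{lemma}

\begin{proof}
A point of $E_j(M)-E_j(C)$ makes $E_j$ a quotient of the Albanese variety
of a smooth projective model of $M$.
An abelian variety has only finitely many simple quotients up to isogeny.
\end{proof}

For a function field $L$ over $C$ and $d \in L^\times$, let
\[
        J(d) := \{\, j \in C^\circ : d y^2 = f_j(x)
        \text{ for some $x \in L$ and $y \in L^\times$} \,\}.
\]
The next lemma is standard. The twists go back to \cite{Denef}.
The definability of isogeny in $\C(t)$ is written out in
\cite[\S3]{Scanlon}, where the idea is traced to lectures of Pheidas;
a refinement with level structure is used in \cite{DembnerFranklin}
to prove that $\C(t)$ is unstable.

\begin{lemma}
\label{L:classes}
Let $L$ be a function field over $C$.
\begin{enumerate}
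\item
There exists $j_0 \in C^\circ$ such that
$C=\{x \in L : f_{j_0}(x) \text{ is a square in $L$}\}$.
Hence $C$ and the sets $J(d)$ are Diophantine in $L$.
\item
There exists $t \in L-C$ such that for every $a \in C^\circ$, the set
$J(f_a(t))$ contains $\{b \in C^\circ : b \sim a\}$
and meets only finitely many isogeny classes.
\item
If $L=C(t)$, then every $j_0 \in C^\circ$ satisfies (1), and
$J(f_a(t))=\{b \in C^\circ : b \sim a\}$.
Hence the relation $\sim$ on $C^\circ$ is Diophantine in $C(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}\hfill

(1) Curves with complex multiplication by different fields are not isogenous,
so there are infinitely many isogeny classes.
By Lemma~\ref{L:Albanese} we can choose $j_0$ with $E_{j_0}(L)=E_{j_0}(C)$.

(2) Choose a valuation on $L$, trivial on $C$ and with value group $\Z$,
and let $t$ have value $-1$.
Then $d:=f_a(t)$ has value $-3$, so it is not a square.
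If $dy^2=f_j(x)$ with $y \ne 0$, then $(x,y\sqrt{d})$ is a nonconstant point
of $E_j$ over $L(\sqrt{d})$.
So Lemma~\ref{L:Albanese} gives the finiteness.
If $b \sim a$, an isogeny $E_a \to E_b$ commutes with $-1$,
so it has the form $(x,y) \mapsto (g(x),y\,h(x))$ for rational functions
$g$ and $h \ne 0$.
Then $f_a(t)h(t)^2=f_b(g(t))$, so $b \in J(d)$.

(3) There is no nonconstant map from the projective line to an elliptic curve.
Also $L(\sqrt{d})$ is now the function field of $E_a$,
so each $j \in J(d)$ gives a nonconstant map $E_a \to E_j$.
\end{proof}

\section{Some facts about modular polynomials}
\label{S:facts}

The facts in this section are versions of Tate's description of the isogenies
between Tate curves. We prove them because we need valuations of arbitrary rank.

Let $j(q)=q^{-1}+744+\cdots \in \Z((q))$ be the expansion of the modular invariant.
Let $Q(s)=s+744s^2+\cdots \in \Z[[s]]$ be the compositional inverse of $1/j(q)$.
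For $n \ge 1$, let $\Psi_n \in \Z[X,Y]$ be the polynomial such that
\[
        \Psi_n(j(q),Y)=\prod_{de=n}\ \prod_{k=0}^{d-1}
        \bigl(Y-j(\zeta_d^k q^{e/d})\bigr),
\]
where $\zeta_d$ is a primitive $d$-th root of unity.
It is the product of the classical modular polynomials of levels $n/m^2$ for
$m^2 \mid n$.
So in each variable it has degree $\sigma:=\sum_{d \mid n} d$
and leading coefficient $\pm 1$,
and $a \sim b$ if and only if $\Psi_n(a,b)=0$ for some $n$;
see \cite[Chapter~5]{Lang}.

\begin{lemma}
\label{L:factorization}
There is a unit $H \in \Z[[s,u]]$ such that
\[
        \prod_{de=n}\bigl(Q(u)^d-Q(s)^e\bigr)
        = H \cdot (su)^\sigma\, \Psi_n(1/s,1/u).
\]
\end{lemma}

\begin{proof}
Put $q=Q(s)$, and work in $A:=\Z[\zeta_n][[q^{1/n},u]]$.
For each of the $\sigma$ triples $\gamma=(d,e,k)$ above, put
$q_\gamma=\zeta_d^k q^{e/d}$ and $u_\gamma=1/j(q_\gamma)$.
Then $u_\gamma$ is a unit times $q^{e/d}$.
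The sum of the exponents $e/d$ over all $\gamma$ is $\sigma$,
so $\prod u_\gamma$ is a unit times $s^\sigma$.
Therefore
\[
        (su)^\sigma \Psi_n(1/s,1/u) = s^\sigma \prod_\gamma (1-u/u_\gamma)
\]
is a unit times $\prod_\gamma (u-u_\gamma)$.
Next, $u-u_\gamma$ is a unit times $Q(u)-Q(u_\gamma)=Q(u)-q_\gamma$,
and the product of the latter over $k$ is $Q(u)^d-Q(s)^e$.
This proves the identity with $H \in A^\times$.
Since $A$ is free over $\Z[[s,u]]$ with a basis containing $1$,
the identity forces $H \in \Z[[s,u]]$.
The constant term of $H$ is an integer that is a unit in $\Z[\zeta_n]$,
so it is $\pm 1$.
\end{proof}

\begin{lemma}
\label{L:powers}
Let $v$ be a valuation on $C$, with valuation ring $\OO$.
Let $a \in C$ satisfy $v(a)<0$.
\begin{enumerate}
\item
If $b \sim a$, then $v(b)<0$, and there are positive integers $d,e$ such that
\[
        b^d/a^e \in 1+a^{-1}\OO+b^{-1}\OO .
\]
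\item
For each $n \ge 1$ there exists $b \sim a$ such that $b/a^n \in 1+a^{-1}\OO$.
\end{enumerate}
\end{lemma}

\begin{proof}\hfill

(1) Suppose that $\Psi_n(a,b)=0$.
Then $a$ is integral over $\Z[b]$, so $v(b)<0$.
Put $s=1/a$, $u=1/b$, $I=s\OO+u\OO$, and $m=\min(v(s),v(u))>0$.
Let $Q_0$ be the sum of the terms of $Q$ of degree less than $n(n+1)$.
Reading Lemma~\ref{L:factorization} modulo monomials of degree $n(n+1)$
and then evaluating, we get
\[
        v\Bigl(\prod_{de=n}\bigl(Q_0(u)^d-Q_0(s)^e\bigr)\Bigr) \ge n(n+1)m.
\]
There are at most $n$ factors, so one of them has value at least
\[
        (n+1)m \ge \min\bigl(v(u^d),v(s^e)\bigr)+m .
\]
But $Q_0(u)^d \in u^d(1+I)$ and $Q_0(s)^e \in s^e(1+I)$.
So for this factor, $v(u^d)=v(s^e)$ and $b^d/a^e=s^e/u^d \in 1+I$.

(2) The sum of the roots of $\Psi_n(j(q),Y)$ is a polynomial in $j(q)$
with integer coefficients, and its expansion begins with $q^{-n}$.
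So that polynomial is monic of degree $n$,
and the sum of the roots of $\Psi_n(a,Y)$ has value $nv(a)$.
Thus some root $b$ has $v(b) \le nv(a)$.
The proof of (1) gives $d,e$ with $de=n$ and $dv(b)=ev(a)$.
Then $e/d \ge n$, so $(d,e)=(1,n)$.
Finally, $b^{-1} \in a^{-1}\OO$.
\end{proof}

\begin{lemma}
\label{L:Tate}
Suppose that $C$ is complete for a real-valued valuation $v$.
For $v(a)<0$, put $q(a):=Q(1/a)$, so that $a=j(q(a))$.
If $v(a)<0$ and $v(b)<0$, then $a \sim b$ if and only if
$q(b)^d=q(a)^e$ for some positive integers $d,e$.
\end{lemma}

\begin{proof}
Evaluate the identity of Lemma~\ref{L:factorization} at $(s,u)=(1/a,1/b)$.
\end{proof}

\section{Defining the integers}
\label{S:integers}

The sets $J(d)$ may contain unwanted isogeny classes.
The following lemma will let us discard them.
A \defi{line} is a $1$-dimensional subspace.

\begin{lemma}
\label{L:lines}
Let $W$ be a $\Q$-vector space, let $\Lambda \subseteq W$ be a finite union of lines,
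and let $e \in W$ be nonzero.
For all but finitely many integers $N$, every $w \in W$ with
$w,\,w+e,\,w+Ne \in \Lambda$ lies in $\Q e$.
\end{lemma}

\begin{proof}
Suppose that $w \notin \Q e$.
Then each line contains at most one point of $w+\Q e$.
So if $w$ and $w+e$ are in $\Lambda$, they lie on distinct lines $\ell$ and $\ell'$
of $\Lambda$, and $(\ell,\ell')$ determines $w$ because $\ell \cap \ell'=0$.
Thus there are only finitely many such $w$,
and each has $w+Ne \in \Lambda$ for only finitely many $N$.
\end{proof}

\begin{proposition}
\label{P:main}
Let $\OO$ be a valuation ring of $C$ containing $\Q$,
with maximal ideal $\mm \ne 0$.
Let $B$ be any set with $\mm \subseteq B \subseteq \OO$,
and let $L$ be a function field over $C$.
For each nonzero $\epsilon \in \mm$ there is a set $S$,
Diophantine in $(L,B)$, such that
\[
        \Z_{>0} \subseteq S \subseteq \Z+\epsilon\OO .
\]
The formula defining $S$ is always the same, apart from its parameters.
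If $L=C(t)$, the parameters can be taken to be $t$, $\epsilon$, and fixed integers.
\end{proposition}

\begin{proof}
Let $v$ be the valuation, and let $\mu \subseteq C^\times$ be the group of
roots of unity.
The residue characteristic is $0$, so $\mu$ maps isomorphically to the group of
roots of unity of the residue field.
Let $I \subseteq \mm$ be an ideal and let $w \in 1+I$.
Then $w$ has an $n$-th root $w_1 \in 1+\mm$, and
$w_1-1=(w-1)/(1+w_1+\cdots+w_1^{n-1}) \in I$.
So $1+I$ is divisible, and therefore
\[
        V:=C^\times/\mu(1+\epsilon^4\OO)
        \qquad\text{and}\qquad
        V':=C^\times/\mu(1+\mm)
\]
are $\Q$-vector spaces. Brackets will denote classes in either of them.
The group $U:=(1+\epsilon^2\OO)/(1+\epsilon^4\OO)$ injects into $V$,
and $1+\epsilon^3x \mapsto x$ is a group isomorphism
$U \to \epsilon^{-1}\OO/\epsilon\OO$.
Hence $U$ is a subspace of $V$, and this isomorphism is $\Q$-linear.

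Choose $j_0$ and $t$ as in Lemma~\ref{L:classes}. Put
\[
        a_0=\epsilon^{-5}, \qquad a_1=(1+\epsilon^3)a_0, \qquad a_2=2a_0,
\]
and $J_i:=\{b \in J(f_{a_i}(t)) : b^{-1} \in \epsilon^4B\}$.
Let $T$ be the set of $(x,y) \in C^2$ such that $\epsilon x \in B$ and such that,
for some $(b_0,b_1,b_2) \in J_0 \times J_1 \times J_2$,
\[
        x-\frac{b_1/b_0-1}{\epsilon^3} \in \epsilon B
        \qquad\text{and}\qquad
        y-\frac{b_2}{b_0} \in \epsilon B .
\]
This set is Diophantine in $(L,B)$, and has the following properties.
\begin{enumerate}
\item\label{I:integers}
For each integer $n \ge 1$, we have $(n,2^n) \in T$.

{\em Proof:}
By Lemma~\ref{L:powers}(2) there is $b_i \sim a_i$ with
$b_i \in a_i^n(1+\epsilon^5\OO)$.
Then $b_i^{-1} \in \epsilon^4\mm$, so $b_i \in J_i$.
Also $b_1/b_0 \in 1+n\epsilon^3+\epsilon^5\OO$ and
$b_2/b_0 \in 2^n+\epsilon^5\OO$.
Now use $\mm \subseteq B$.

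\item\label{I:first}
The classes in $C/\epsilon\OO$ of the first coordinates of the elements of $T$
lie in a finite union of lines.

{\em Proof:}
If $(b_0,b_1,b_2)$ witnesses $(x,y) \in T$, then $x \in \epsilon^{-1}\OO$
gives $b_1/b_0 \in 1+\epsilon^2\OO$.
So $v(b_1)=v(b_0)$, and $x+\epsilon\OO$ corresponds to $[b_1/b_0] \in U$.
Let $(b_0',b_1',b_2')$ witness $(x',y') \in T$, and suppose that
$b_i' \sim b_i$ for $i=0,1$.
By Lemma~\ref{L:powers}(1), $[b_i']=r_i[b_i]$ in $V$ for some $r_i \in \Q_{>0}$.
Applying $v$ gives $v(b_i')=r_iv(b_i)$, so $r_0=r_1=:r$.
Hence $x' \equiv rx \pmod{\epsilon\OO}$.
By Lemma~\ref{L:classes}(2), there are only finitely many possibilities for
the isogeny classes of $b_0$ and $b_1$.

\item\label{I:pairs}
The elements $(x+\epsilon\OO,[y]) \in C/\epsilon\OO \oplus V'$,
for $(x,y) \in T$ with $y \in \OO^\times$, lie in a finite union of lines.

{\em Proof:}
Since $y$ is a unit, $v(b_2)=v(b_0)$, and $[y]=[b_2/b_0]$ in $V'$.
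Now repeat the proof of \eqref{I:first} with $i=0,1,2$.
\end{enumerate}

Choose $N \ge 1$ satisfying Lemma~\ref{L:lines} both for the lines in
\eqref{I:first} with $e=1+\epsilon\OO$, and for the lines in \eqref{I:pairs} with
$e=(1+\epsilon\OO,[2])$.
Let $D$ be the set of $x$ such that $x$, $x+1$, and $x+N$ are first coordinates
of elements of $T$.
By \eqref{I:integers} and \eqref{I:first},
\[
        \Z_{>0} \subseteq D \subseteq \Q+\epsilon\OO .
\]
Let $S$ be the set of $x$ for which there exists $y \in D$ such that
\[
        \epsilon \in y^2B
        \qquad\text{and}\qquad
        (x,y),\ (x+1,2y),\ (x+N,2^Ny) \in T .
\]
Taking $y=2^n$ shows that $S$ contains each integer $n \ge 1$.

Conversely, let $y$ witness $x \in S$, and write $y \in y_0+\epsilon\OO$
with $y_0 \in \Q$.
Since $\epsilon \in y^2\OO$, we have $y_0 \ne 0$.
So $y$ is a unit, and $[y]=[y_0]$ in $V'$.
By \eqref{I:pairs} and the choice of $N$, there is a rational number $r=c/d$
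with $x \in r+\epsilon\OO$ and $y_0^d/2^c \in \mu(1+\mm)$.
Since $\Q \cap \mm=0$, the rational number $y_0^d/2^c$ is $\pm1$.
Comparing exponents of $2$ gives $d \mid c$.
Thus $x \in \Z+\epsilon\OO$.

The parameters used are $j_0$, $t$, $\epsilon$, $N$, and $2^N$.
If $L=C(t)$, then each $J_i$ lies in one isogeny class,
by Lemma~\ref{L:classes}(3).
Then a single line suffices in each of \eqref{I:first} and \eqref{I:pairs},
and by \eqref{I:integers} this line is $\Q e$.
So we may take $j_0=1$ and $N=2$.
\end{proof}

\begin{remark}
Reading off $n$ from the first-order term of $(1+\epsilon^3)^n$ is analogous to
the evaluation of multiples of a point in \cite{Denef}.
The characterization of the integers as the rational $r$ for which $2^r$
is rational was used by Laczkovich \cite{Laczkovich} for the exponential function.
\end{remark}

\begin{corollary}
\label{C:H10}
In the situation of Proposition~\ref{P:main},
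a polynomial $f \in \Z[X_1,\ldots,X_n]$ has a zero in $\Z^n$ if and only if
$f(x_1-x_1',\ldots,x_n-x_n')=0$ for some $x_i,x_i' \in S$.
Hence Hilbert's tenth problem for $(L,B)$ is undecidable.
\end{corollary}

\begin{proof}
Every integer is a difference of two elements of $S$.
Conversely, a solution in $S$ is congruent modulo $\epsilon\OO$ to a tuple of
integers, and gives $z \in \Z^n$ with $f(z) \in \Z \cap \epsilon\OO=0$.
Hilbert's tenth problem over $\Z$ is undecidable \cite{Matiyasevich}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:H10}]
Let $K$ be a function field over a non-archimedean real closed field $R$.
Put $C=R(i)$ and $L=K(i)$, where $i^2=-1$.
Let $\OO$ be the set of $z \in C$ such that $z\bar{z} \le n$ for some integer $n$.
This is a valuation ring containing $\Q$.
Its maximal ideal $\mm$ consists of the infinitesimals, so $\mm \ne 0$.
The unit disc
\[
        B:=\{\, x+iy : x,y \in R, \text{ and $x^2+y^2+w^2=1$ for some $w \in R$}\,\}
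\]
satisfies $\mm \subseteq B \subseteq \OO$.

Identify $L$ with $K^2$ using the basis $1,i$,
so that an equation over $L$ becomes two equations over $K$.
By Lemma~\ref{L:classes}(1), $R=K \cap C$ is Diophantine in $K$,
and hence so is $B$.
So the systems in Corollary~\ref{C:H10} translate effectively into systems of
equations over $K$.
Their coefficients lie in the ring generated by the coordinates of the parameters.
\end{proof}

\begin{remark}
If $K=R(x,y)$ with $x^2+y^2+1=0$, then $L=C(x+iy)$.
So the ring of coefficients can be taken to be $\Z[x,y,\epsilon]$,
for any nonzero infinitesimal $\epsilon \in R$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{T:Z}]
Keep the notation of the previous proof.
Let $\eta \in R$ be a positive infinitesimal, and let $S$ be given by
Proposition~\ref{P:main} for $\epsilon=\eta^2$. Put
\[
        S_\eta:=\{\, x \in R : |x-s| \le \eta s
        \text{ for some $s \in S \cap R$ with $s \ge 1$} \,\}.
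\]
The order on $R$ is defined by squares.
So there is one formula $\psi(x,\vec{z})$, independent of $K$ and $\eta$,
that defines $S_\eta$ for suitable parameters $\vec{z}$ in $K$.

We have $1 \in S_\eta$.
Suppose that $s$ witnesses $x \in S_\eta$.
Then $s=n+\delta$ with $n \in \Z_{>0}$ and $\delta \in \eta^2\OO$. So
\[
        |x-n| \le \eta n+\eta|\delta|+|\delta| \le \eta(n+1).
\]
This shows that $x \in \Z_{>0}+\eta\OO$.
Since $n+1 \in S$, it also shows that $x+1 \in S_\eta$.

Following \cite{Robinson}, let $P$ be the intersection of all the sets
$\psi(K,\vec{z})$ that contain $1$ and are closed under $x \mapsto x+1$.
Then $P$ is defined by a formula without parameters,
and it contains $\Z_{>0}$ in every field of characteristic~$0$.
In our field $K$, it is contained in every $S_\eta$.
So each $x \in P$ has the form $n+\delta$ with $n \in \Z_{>0}$
and $\delta \in R$ infinitesimal.
If $\delta \ne 0$, then $x \notin \Z_{>0}+\eta\OO$ for $\eta=\delta^2$,
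a contradiction.
Thus $P=\Z_{>0}$.
Let $\phi(x)$ say that $x$ is a difference of two elements of $P$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:classes}]
The element $-1$ is a square in class (1) and not in the others.
By \cite[Theorem~1.4]{PoonenPop}, a single formula defines the constant field $k$
in all function fields over large fields, and real closed fields are large.
Consider the sentence saying that there exists $c \in k$ such that for every $x$
satisfying $\phi$, the element $c-x$ is the square of an element of $k$.
It holds in class (3) by Theorem~\ref{T:Z}.
It fails in class (2), because by construction every integer satisfies $\phi$
in every field of characteristic~$0$.
\end{proof}

\section{Adding a valuation to $C(t)$}
\label{S:C(t)}

Corollary~\ref{C:H10} does not cover $p$-adic valuations, so we begin with those.
Let $\OO \ne C$ be a valuation ring of $C$ such that $\OO[1/p]=C$ for a prime $p$.
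Dividing the value group by the largest convex subgroup not containing the
value of $p$ gives a real-valued valuation $v$ on $C$ with $v(p)=1$.
Elements of $\OO$ have $v \ge 0$, and elements with $v>0$ lie in the
maximal ideal of $\OO$.
The completion $\widehat{C}$ of $(C,v)$ is algebraically closed.
In $\widehat{C}$, write $x \equiv y \pmod{z}$ to mean $v(x-y) \ge v(z)$.

The next proposition turns a value into an approximation of the same number
inside the field.

\begin{proposition}
\label{P:p-adic}
There is a set $X \subseteq C^\times \times \OO \times C^\times$,
Diophantine in $(C(t),\OO)$, such that:
\begin{enumerate}
\item
If $(z,x,\theta) \in X$, then $\nu:=v(z)$ is rational,
and $x \equiv \nu \pmod{\theta}$.
\item
For all integers $n \ge 0$ and $N \ge 1$, we have $(p^n,n,p^N) \in X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X$ be the set of $(z,x,\theta) \in C^\times \times \OO \times C^\times$
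for which there exist $b_0,b_1,b_2,\eta \in C^\times$ and $y_0,y_1,y_2 \in C$
such that, with $b_k':=b_k(1+y_k)$ and $\delta:=y_1-y_0$:
\begin{enumerate}
\item[(a)] $b_0 \sim b_1 \sim b_2$ and $b_0' \sim b_1' \sim b_2'$;
\item[(b)] $pb_1/b_0$ and $zb_2/b_0$ lie in $\OO^\times$;
\item[(c)] $\eta \in p\OO$, and $b_k^{-1} \in \eta\OO$ and
$y_k^2 \in p\eta\OO$ for each $k$;
\item[(d)] $\theta \in p\OO$, $\ \eta \in \theta\delta\OO$, and
$(y_2-y_0)/\delta-x \in \theta\OO$.
\end{enumerate}
Condition (c) implies $v(y_k) \ge 1$ and $v(b_k')=v(b_k)<0$,
so $b_k,b_k' \in C^\circ$.
Thus $X$ is Diophantine by Lemma~\ref{L:classes}(3).

(1) Put $r_k=-v(b_k)$. By (b), $r_1=r_0+1$ and $r_2=r_0+\nu$.
By Lemma~\ref{L:Tate} the ratios $r_k/r_0$ are rational.
Hence $r_0$, $r_1$, $r_2$, and $\nu$ are rational.

Extend the logarithm series to a homomorphism
$\log \colon \widehat{C}^\times \to \widehat{C}$.
By (a) and Lemma~\ref{L:Tate}, both $r_k^{-1}\log q(b_k)$ and
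$r_k^{-1}\log q(b_k')$ are independent of $k$.
So there is $\lambda \in \widehat{C}$ with
$\log\bigl(q(b_k)/q(b_k')\bigr)=r_k\lambda$ for all $k$.
On the other hand, (c) gives
\[
        q(b_k)/q(b_k')=(1+y_k)(1+w_k)
        \qquad\text{with } v(w_k) \ge v(\eta) \ge 1 .
\]
If $v(y) \ge 1$, then $\log(1+y) \equiv y \pmod{y^2/p}$.
Using (c) again, we get $r_k\lambda \equiv y_k \pmod{\eta}$. Therefore
\[
        \lambda \equiv \delta \pmod{\eta}
        \qquad\text{and}\qquad
        \nu\lambda \equiv y_2-y_0 \pmod{\eta}.
\]
Dividing by $\delta$ and using (d) gives $\lambda/\delta \equiv 1$ and
$\nu\lambda/\delta \equiv x \pmod{\theta}$.
Since $v(\theta)>0$ and $v(x) \ge 0$, it follows that $\nu \equiv x \pmod{\theta}$.

(2) Put $M=N+3$, $\ \eta=p^{2M-2}$, and $(r_0,r_1,r_2)=(3M,\,3M+1,\,3M+n)$.
Let $a=1/p$, $\ a'=(1+p^M)a$, and $u=q(a)/q(a')$. Then $v(u-1)=M$.
Take
\[
        b_k=j\bigl(q(a)^{r_k}\bigr), \qquad
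        b_k'=j\bigl(q(a')^{r_k}\bigr), \qquad
        y_k=b_k'/b_k-1 .
\]
By Lemma~\ref{L:Tate}, $b_k \sim a$ and $b_k' \sim a'$.
In particular these elements are algebraic over $\Q$, so they lie in $C$,
and (a) holds.
We have $p^{r_k}b_k \equiv 1 \pmod{p}$, which gives (b).
Next, $y_k \equiv u^{r_k}-1 \pmod{p^{3M}}$.
So $v(y_k) \ge M$ and $v(\delta)=M$, and
\[
        \frac{y_2-y_0}{\delta} \equiv \frac{u^n-1}{u-1} \equiv n \pmod{p^M}.
\]
Since elements of positive value lie in $\OO$, conditions (c) and (d) follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:valuation}]
Let $\OO=B \cap C$. This is a valuation ring of $C$,
and it is Diophantine in $(C(t),B)$ by Lemma~\ref{L:classes}.

\underline{Case 1}: $\OO=C$.

Then $B$ is the local ring of a point of the projective line over $C$.
Hilbert's tenth problem for this ring is undecidable \cite{Zahidi}.

\underline{Case 2}: The ring $\OO_1$ generated by $\OO$ and $\Q$ is not $C$.

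Then $\OO_1$ is a valuation ring containing $\Q$,
and its maximal ideal $\mm_1$ satisfies $0 \ne \mm_1 \subseteq \OO \subseteq \OO_1$.
Apply Corollary~\ref{C:H10} to the valuation ring $\OO_1$ and the set $\OO$.

\underline{Case 3}: $\OO \ne C$ and $\OO_1=C$.

Then exactly one prime $p$ is a non-unit of $\OO$, and $\OO[1/p]=C$.
Let $v$ and $X$ be as in Proposition~\ref{P:p-adic}.
Let $P$ be the set of $z \in C^\times$ such that $(z',x,px) \in X$ and
$x/z \in \OO^\times$ for some $z'$ and $x$.
For such $z$, the rational number $\nu=v(z')$ satisfies $v(x-\nu)>v(x)$,
so $v(z)=v(x)=v(\nu)$ is a nonnegative integer.
Conversely, $p^n \in P$ for each $n \ge 0$: take $z'=p^{p^n}$ and $x=p^n$.

Let $\Pi$ be the set of $(z_1,z_2,z_3) \in P^3$ for which there exist
$x_1,x_2,x_3$ such that $x_1x_2=x_3$ and $(z_k,x_k,pz_1z_2z_3) \in X$ for each $k$.
If $n_1n_2=n_3$ in $\Z_{\ge 0}$, then $(p^{n_1},p^{n_2},p^{n_3}) \in \Pi$.
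Conversely, let $(z_1,z_2,z_3) \in \Pi$ and $n_k=v(z_k)$.
Then $n_1n_2-n_3$ is divisible by $p^{1+n_1+n_2+n_3}$,
which exceeds its absolute value. So $n_1n_2=n_3$.

Now take a system of equations of the forms $n_i=1$, $\ n_i+n_j=n_k$, and
$n_in_j=n_k$.
Replace these by $z_i=p$, $\ z_iz_j=z_k$, and $(z_i,z_j,z_k) \in \Pi$,
respectively, with all $z_i \in P$.
The maps $n \mapsto p^n$ and $z \mapsto v(z)$ show that the first system has a
solution in $\Z_{\ge 0}$ if and only if the second has a solution.
The former question is undecidable \cite{Matiyasevich}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:approximate}]
Let $C$ be the field of complex Puiseux series,
and let $\mm$ be the set of series of positive order.
We claim that $F=(F_1,\ldots,F_m)$ is approximately solvable over $\C(t)$
if and only if $F(y) \in \mm^m$ for some $y \in C(t)^n$,
where $\mm^m$ denotes the Cartesian power.

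For each $d$, consider the constant vectors of the form $F(y)$ with $y$ of
degree at most $d$.
By quantifier elimination, they are the points of a constructible set $Z_d$
defined over $\Q$, and the same $Z_d$ serves over $\C$ and over $C$.
Approximate solvability means that $0$ is in the closure of $Z_d(\C)$ for some $d$,
and the Euclidean and Zariski closures agree.
If $0$ is in the closure, then either $0 \in Z_d(\C)$,
or $0$ is in the closure of a curve contained in $Z_d$.
In the second case, a parametrization of a branch at $0$ is a point of $Z_d(C)$
with coordinates in $\mm$.
Conversely, any such point reduces modulo $\mm$ to $0$,
so $0$ lies in the Zariski closure. This proves the claim.

Given $f \in \Z[X_1,\ldots,X_r]$, apply Corollary~\ref{C:H10} with $L=C(t)$ and
$B=\mm$, treating $\epsilon$ as an unknown subject to $\epsilon \in \mm$ and
$\epsilon\epsilon'=1$.
By the last sentence of Proposition~\ref{P:main}, we obtain effectively
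a finite system of conditions $G=0$ and $G \in \mm$, with coefficients in $\Z[t]$,
that is solvable in $C(t)$ if and only if $f$ has a zero in $\Z^r$.
Replace each equation $G=0$ by the two conditions $G \in \mm$ and $tG \in \mm$.
These are equivalent to it, because $t \notin C$.
By the claim, the resulting list of polynomials is approximately solvable
over $\C(t)$ if and only if $f$ has a zero in $\Z^r$.
\end{proof}

\end{document}
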